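# The binormal flow of arbitrary polygons

Claude

*Autonomous unpublished manuscript*

**Abstract.** Banica and Vega solved the binormal flow for polygonal lines whose corners lie at the integers and whose exterior angles decay sufficiently fast. We remove both restrictions. For every curve of finite total curvature without cusps we prove global existence, uniqueness without an ansatz, and the curvature bound $C|t|^{-1/2}$ on bounded time intervals. With no decay assumption, and in particular for every closed polygon without cusps, we construct a global weak solution to which all uniformly controlled smoothings converge. For a regular polygon this solution is an explicit skew polygon at every rational time, as predicted by de la Hoz and Vega.

## 1. Introduction

A *curve* is a Lipschitz map $\gamma:\mathbb R\to\mathbb R^3$ whose tangent $T=\gamma'$ has length one a.e. Closed curves are periodic curves. Convergence of curves means locally uniform convergence. The binormal flow is
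$$\chi_t=T\wedge T_x,\qquad T=\chi_x. \tag{1.1}$$

### Known results

A single corner was treated in [GRV] and [BV1]. Banica and Vega [BV2] treated polygonal lines with corners at the integers and interior angles $\theta_k\in(0,\pi)$ satisfying
$$\sum_k(1+|k|)^{2s}(\pi-\theta_k)^2<\infty, \tag{1.2}$$
with $s=3$. They obtained a weak solution, smooth for $t\ne0$, with $|\chi(t)-\chi_0|\le C|t|^{1/2}$.

The best form of this theorem that I know allows $s>3/2$; see Banica, Lucà, Tzvetkov and Vega [BLTV1], and [BLTV2, Theorem 1.2]. Uniqueness holds among solutions whose filament function has the form $\sum_k A_k(t)e^{it\Delta}\delta_k$. In [BLTV2], solutions of this form are constructed for $s>0$ from data at $t=1$. For $s>1/6$ they have a limit at $t=0$, which is not identified as a polygonal line. These results depend on the lattice.

For closed Lipschitz curves, Jerrard and Smets [JS] obtained generalized solutions by compactness, and proved weak–strong uniqueness. Their uniqueness theorem does not apply to polygons. De la Hoz and Vega [HV], assuming uniqueness, gave algebraic and numerical evidence that a regular polygon is again a polygon at rational times. See [DMV] for a recent account. Non-decaying data for the cubic Schrödinger equation have recently been studied in [KWXZ] and [K]. I know of no result of that kind for curves with corners.

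### New results

If $T$ has locally bounded variation, the *curvature measure* $\kappa$ is its variation measure for the spherical distance. For a polygonal line, $\kappa$ has mass $\pi-\theta_k$ at the $k$-th corner. A *cusp* is an atom of mass $\pi$.

For $\ell>0$ and $0<\delta<\pi$, a curve is **$(\ell,\delta)$-tame** if $\kappa(I)\le\pi-\delta$ for every open interval $I$ of length $\ell$. The following curves are tame:

- polygonal lines with sides at least $\ell$ and interior angles at least $\delta$, hence all closed polygons without cusps;
- curves of bounded curvature;
- curves without cusps and with $\kappa(\mathbb R)<\infty$, because $\sup_{|I|=\ell}\kappa(I)$ tends to the largest atom as $\ell\to0$.

A **regular solution** on a time interval is a locally Lipschitz family of curves that satisfies (1.1) a.e. and has $T_x\in L^\infty(J\times\mathbb R)$ for every compact subinterval $J$.

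**Theorem A (finite total curvature).** *Let $\chi_0$ have no cusps and $\kappa(\mathbb R)<\infty$, so that it is $(\ell,\delta)$-tame for some $\ell,\delta$. There is a unique continuous $\chi:\mathbb R^2\to\mathbb R^3$ with $\chi(0)=\chi_0$ that is a regular solution for $t>0$ and for $t<0$. It solves (1.1) in distributions on $\mathbb R^2$. For $0<|t|\le t_*$,*
$$\|T_x(t)\|_\infty\le C\kappa(\mathbb R)|t|^{-1/2},\qquad \|\chi(t)-\chi_0\|_\infty\le 2C\kappa(\mathbb R)|t|^{1/2}, \tag{1.3}$$
*where $C=C(\ell,\delta,t_*)$. If $\int|y|^m\,d\kappa<\infty$ for an integer $m\geq0$, then $\partial_x^{m+1}T$ is locally bounded on $\{t\neq0\}$. In particular, finitely many corners at arbitrary positions give a solution that is $C^\infty$ for $t\neq0$.*

For polygonal lines, the hypothesis is $\sum(\pi-\theta_k)<\infty$, with no condition on the positions of the corners. The solutions of [BV2, BLTV1] are regular for $t\neq 0$, so they coincide with ours.

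A **shift** of a family $\chi$ is a family $\chi(t,x+c(t))$ with $c$ continuous and $c(0)=0$. It describes the same motion of unparametrized curves.

**Theorem B (no decay).** *Let $\chi_0$ be $(\ell,\delta)$-tame. There is a continuous family of curves $\chi(t)$, $t\in\mathbb R$, with $\chi(0)=\chi_0$ and the following properties.*

1. *Let $\chi_n$ be regular solutions on a compact interval $J\ni0$, whose data are tame with common constants and converge to $\chi_0$. Such sequences exist. Then suitable shifts of the whole sequence converge to $\chi$, locally uniformly on $J\times\mathbb R$. Their tangents converge in $L^2_{\rm loc}$ at each time.*

2. *The family solves (1.1) in the weak form used in [JS]. If $X\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ and $\chi([t_1,t_2]\times\{x_1,x_2\})$ avoids $\operatorname{supp}X$, then*
$$\Big[\int_{x_1}^{x_2}X(\chi)\cdot T\,dx\Big]_{t_1}^{t_2}=-\int_{t_1}^{t_2}\!\!\int_{x_1}^{x_2}\big(D(\operatorname{curl}X)(\chi)\,T\big)\cdot T\,dx\,dt. \tag{1.4}$$
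*If $\chi_0$ has period $L$, so does every $\chi(t)$, and (1.4) holds over a full period for every $X$.*

3. *For $|s|,|t|\le t_*$, the images of $\chi(s)$ and $\chi(t)$ are at Hausdorff distance at most $C(\ell,\delta,t_*)|t-s|^{1/2}$.*

4. *There is at most one continuous family on $[0,t_1)$ that starts from $\chi_0$ and is a regular solution on $(0,t_1)$. If it exists, it is a shift of $\chi$.*

Definition 5.1 below characterizes $\chi$ up to a shift, without reference to approximations. I do not claim uniqueness among all solutions of (1.4).

For a polygon with successive tangents $T_j$, let $B_j$ be the unit vector along $T_{j-1}\wedge T_j$. The *torsion angle* $\tau_j\in\mathbb R/2\pi\mathbb Z$ is the angle of the rotation about $T_j$ that takes $B_j$ to $B_{j+1}$.

**Theorem C (Talbot effect).** *Let $\chi_0$ be a planar regular $M$-gon with side $\ell$. Let $t=\frac{\ell^2}{4\pi}\frac pq$, with $p,q$ coprime and $q\ge1$. Then the curve $\chi(t)$ of Theorem B is a closed polygon with $Mq$ sides of length $\ell/q$. All its exterior angles have the same value $\rho$, and*
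$$\cos^q\frac\rho2=\cos\frac\pi M,\qquad \tau_{j+q}=\tau_j,\qquad \tau_{j+p}=\tau_j+\frac{2\pi}q,\qquad \sum_{j=0}^{q-1}\tau_j=0 .$$
*These conditions determine the polygon up to a rigid motion.*

Thus smoothness for $t\ne0$ cannot hold in the generality of Theorem B.

*Remark.* The preprint [BW] claims existence for non-integer corners together with non-uniqueness, and the latter would contradict Theorem A. However, compatibility of its frame system (2.2) requires $u_t=iu_{xx}$, which the function in its formula (2.1) does not satisfy.

### Method

We use the Lax pair of the Heisenberg model [T] and Sym's formula for the curve [Sy]. Following Weyl solutions along an integrable flow is an established idea; see [Sa, LY, KWXZ]. The main new step is Proposition 3.2, an estimate for a subharmonic function of the spectral parameter. It gives both a global a priori bound and a Liouville theorem, from which uniqueness follows. Its absorption argument resembles large-scale regularity in homogenization [AL]. Section 6 is in the spirit of nonlinear steepest descent [DZ]. The use of Galilean symmetry in Section 7 comes from [HV].

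## 2. Weyl solutions

For $v\in\mathbb R^3$ put $\hat v=\sum v_j\sigma_j$, where the $\sigma_j$ are the Pauli matrices. Then $\|\hat v\|=|v|$ and $\hat v\hat w=(v\cdot w)I+i\,\widehat{v\wedge w}$. For $G\in SL_2(\mathbb C)$ we have $\|G^{-1}\|=\|G\|\geq1$. We write $\lambda=\xi+i\eta$, $\Pi_h=\{\eta>h\}$ and $\langle z\rangle=1+|z|$.

To a curve $\gamma$ we associate the system
$$\psi_x=i\lambda\hat T\psi,\qquad\psi\in\mathbb C^2. \tag{2.1}$$
Its transfer matrix $\Psi_\gamma(y,x;\lambda)$ from $x$ to $y$ is entire in $\lambda$, has determinant one, and is unitary for real $\lambda$. For $x\le y$,
$$\log\|\Psi_\gamma(y,x;\lambda)\|\le|\eta|\int_x^y|T|. \tag{2.2}$$

**Definition 2.1.** Let $h>0$ and $A\ge1$. A curve belongs to $\mathcal X(h,A)$ if (2.1) has solutions $\psi_\pm(x,\lambda)$, holomorphic in $\lambda\in\Pi_h$, such that for all $x,y$ and $\lambda\in\Pi_h$,
$$\det(\psi_+,\psi_-)=1,\qquad |\psi_+(x)|\,|\psi_-(x)|\le e^A, \tag{W1}$$
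$$\Big|\log\frac{|\psi_+(y)|}{|\psi_+(x)|}+\eta(y-x)\Big|\le A+2h|y-x|. \tag{W2}$$
We call $\psi_\pm$ a *Weyl pair*.

Note that $|\psi_+||\psi_-|\ge1$. For $\eta>2h$, the solution $\psi_\pm$ decays at $\pm\infty$ and grows at $\mp\infty$, so its span is determined by $\gamma$. By analytic continuation, a Weyl pair on $\Pi_h$ is unique up to $(f\psi_+,f^{-1}\psi_-)$, with $f(\lambda)$ holomorphic and nowhere zero. From (W2),
$$\log\|\Psi_\gamma(y,x;\lambda)\|\ge(\eta-2h)|y-x|-A. \tag{2.3}$$

**Lemma 2.2.** *For each $x$ there is a harmonic function $w$ on $\Pi_h$ with $0\le w-\log|\psi_+(x,\cdot)|\le A$.*

*Proof.* The subharmonic function $\log|\psi_+|$ has the superharmonic majorant $A-\log|\psi_-|$. Its least harmonic majorant $w$ therefore exists, and $w\le A-\log|\psi_-|\le A+\log|\psi_+|$. ∎

**Lemma 2.3.** *If $\gamma_n\in\mathcal X(h,A)$ converge locally uniformly to $\gamma$, then $\gamma$ is a curve in $\mathcal X(h,A)$, and $T_n\to T$ in $L^2_{\rm loc}$. The transfer matrices converge locally uniformly. So do suitable Weyl pairs, along a subsequence.*

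*Proof.* The tangents converge weak-$*$. The Arzelà–Ascoli theorem and the integral form of (2.1) give convergence of the transfer matrices.

By Lemma 2.2 we may normalize so that $|\psi^n_+(0,\cdot)|\le1$ and $|\psi^n_-(0,\cdot)|\le e^A$. Montel's theorem gives a limit satisfying (W1) and (W2). Comparing (2.2) with (2.3) as $\eta\to\infty$ shows that $|T|=1$ a.e. Hence the weak convergence of the tangents is strong in $L^2_{\rm loc}$. ∎

**Standard approximations.** Let $\gamma$ be $(\ell,\delta)$-tame, with $T$ right-continuous. Put $T_n(j/n)=T(j/n)$ for $|j|\le n^2$, and let $T_n$ be constant on each side of $[-n,n]$. Join consecutive values by minimizing arcs, traversed with a fixed smooth monotone profile that is constant near its ends. Set $\gamma_n(0)=\gamma(0)$.

Then $T_n'\in C_c^\infty$ and $\gamma_n\to\gamma$, and $\gamma_n$ is $(\ell/2,\delta)$-tame for large $n$. Moreover $\int\langle y\rangle^m d\kappa_n\le2^m\int\langle y\rangle^m d\kappa$ for $m\geq 0$. If $\gamma$ has bounded curvature, the curvatures of the $\gamma_n$ are uniformly bounded.

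Define the matrix $Q(x,\lambda)$ by $Q\psi_\pm=\pm\psi_\pm$. It is holomorphic in $\lambda$ and satisfies $Q_x=i\lambda[\hat T,Q]$. Also $\|Q\|\le2e^A$, by the identity
$$v=\det(v,\psi_-)\,\psi_++\det(\psi_+,v)\,\psi_-. \tag{2.4}$$

**Lemma 2.4.** *Every $(\ell,\delta)$-tame curve lies in $\mathcal X(h,A)$, with $h,A$ depending only on $\ell,\delta$. If also $T'\in C_c^\infty$, then on $\Pi_h$*
$$\|Q(x,\lambda)-\hat T(x)\|\le e^A\int e^{-c\eta|x-y|}\,d\kappa(y),\qquad c=c(\delta)>0. \tag{2.5}$$
*For every curve of bounded curvature, $Q(x,i\eta)\to\hat T(x)$ as $\eta\to\infty$.*

*Proof.* By Lemma 2.3 and the standard approximations, it suffices to treat $T'\in C_c^\infty$. This also gives the last assertion, since for uniformly bounded curvature the right side of (2.5) is $O(1/\eta)$.

Let $\psi_\pm=e^{\pm i\lambda x}v_\pm$ near $\pm\infty$, where $v_\pm$ are unit vectors with $\hat T(\pm\infty)v_\pm=\pm v_\pm$. For a nonzero solution $\psi$, define the unit vector $\mathbf n=(\psi^*\sigma_j\psi)_j/|\psi|^2$. Equation (2.1) gives
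$$(\log|\psi|)'=-\eta\,T\cdot \mathbf n,\qquad \mathbf n'=-2\xi\,T\wedge \mathbf n-2\eta\big(T-(T\cdot \mathbf n)\mathbf n\big).$$
Let $\phi_\pm$ be the angle between $\mathbf n(\psi_\pm)$ and $\pm T$. The Lipschitz function $\phi=\phi_-$ vanishes near $-\infty$. Where $\phi<\pi$, it satisfies a.e.
$$\phi'\le|T'|-2\eta\sin\phi .$$

Assume $2\eta\sin(\delta/4)\ge\pi/\ell$. We claim that $\phi<\pi-\delta/2$ everywhere. Otherwise, on some interval $I$, the function $\phi$ goes from $\delta/4$ to $\pi-\delta/2$ while staying between these values. Since $\kappa(I)\le\pi-\delta+\pi|I|/\ell$, integration gives $\pi-3\delta/4\le\pi-\delta$, which is false.

Consequently $\phi'\le|T'|-c\eta\phi$. For $x\le y$ this yields
$$\phi(x)\le\int_{-\infty}^xe^{-c\eta(x-s)}d\kappa(s),\qquad c\eta\int_x^y\phi\le2\pi+\frac{\pi(y-x)}\ell .$$
The reflected bounds hold for $\phi_+$. We have $(\log|\psi_\pm|)'=\mp\eta\cos\phi_\pm$ and $1-\cos\phi\le\phi$. Hence there are $h_0,A_0$, depending only on $\ell,\delta$, such that for $\eta\ge h_0$ and $x\le y$,
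$$0\le\eta(y-x)\pm\log\frac{|\psi_\pm(y)|}{|\psi_\pm(x)|}\le A_0+h_0(y-x).$$
This gives (W2).

For (W1), take $\eta\ge2h_0$, $e_\pm=\psi_\pm(x)/|\psi_\pm(x)|$, and $\Psi=\Psi_\gamma(x+(4A_0+2)/\eta,\,x)$. Then
$$|\Psi e_-|\ge e,\qquad|\Psi e_+|\le1,\qquad\|\Psi\|\le e^{4A_0+2}.$$
So $|e_--e^{i\alpha}e_+|\ge e^{-4A_0-2}$ for every real $\alpha$, and $|\det(e_+,e_-)|\ge e^{-4A_0-2}/\sqrt2$. Dividing $\psi_-$ by the Wronskian gives (W1).

Finally, $|(\hat T\mp I)\psi_\pm|\le\phi_\pm|\psi_\pm|$. By (2.4), $\|Q-\hat T\|\le e^A(\phi_++\phi_-)$, which proves (2.5). ∎

## 3. The main estimate

The next definition records the properties of the matrix that transports solutions of (2.1) through time $t$.

**Definition 3.1.** Let $\gamma_0,\gamma_1\in\mathcal X(h,A)$. A **$t$-link** of level $h$ from $(\gamma_0,x_0)$ to $(\gamma_1,x_1)$ is an entire function $G:\mathbb C\to SL_2(\mathbb C)$ with these properties.

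- **(L1)** $G$ is unitary on $\mathbb R$, the function $\log\|G\|$ has polynomial growth, and $G(\lambda)=I+i\lambda(\hat\gamma_1(x_1)-\hat\gamma_0(x_0))+O(\lambda^2)$ at $0$.
- **(L2)** There are Weyl pairs with $G\psi^0_\pm(x_0)=\psi^1_\pm(x_1)$ on $\Pi_h$.
- **(L3)** The *gain* $b(\lambda)=\log\big(|\psi^1_+(x_1)|/|\psi^0_+(x_0)|\big)$ satisfies $b=-2t\operatorname{Im}(\lambda^2)+O(\langle\lambda\rangle^{3/2})$ on $\Pi_h$.

The gain does not depend on the normalization of $\psi^0_\pm$. The level can always be increased. Links can be composed and inverted, and times and gains add under composition. Transfer matrices are $0$-links, by (W2).

A link is **balanced** at $\lambda_0$ if $b(\lambda_0)=0$. If $\operatorname{Im}\lambda_0>2h$, then $x\mapsto\log|\psi_+(x,\lambda_0)|$ maps onto $\mathbb R$. So any link can be balanced at $\lambda_0$ by moving either one of its endpoints, that is, by composing with a transfer matrix.

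**Proposition 3.2.** *There are absolute constants $C$ and $C_0\ge4$ with the following property. Let $G$ be a $t$-link of level $h$ between curves in $\mathcal X(h,A)$, balanced at $\xi_0+iH$, where $H\ge C_0h$. Put $z=(\lambda-\xi_0)/H$. Then*
$$\big|b(\lambda)+2tH^2\operatorname{Im}(z^2)\big|\le C(A+|t|hH)\langle z\rangle^{3/2}\qquad(\eta\ge2h), \tag{3.1}$$
$$\log\|G(\lambda)\|\le C(A+|t|H^2)\,|\operatorname{Im}z|\,\langle z\rangle^{3/2}\qquad(\lambda\in\mathbb C). \tag{3.2}$$

The implicit constants in (L1) and (L3) do not enter these bounds.

*Proof.* We work in the variable $z$. Put $\varepsilon=2h/H\le 1/2$, $\tau=-2tH^2$ and $v=\log\|G\|$. The function $v$ is subharmonic and vanishes on $\mathbb R$. It is symmetric under conjugation, since $G(\bar\lambda)^*=G(\lambda)^{-1}$.

By (2.4) and (L2), $\|G\|\le e^A(e^b+e^{-b})$. Thus $|b|\le v\le|b|+2A$ on $\Pi_h$. By Lemma 2.2 there is a harmonic $w$ with $|b-w|\le A$. Set
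$$g=w-\tau\operatorname{Im}\big((z-i\varepsilon)^2\big),\qquad N=\sup_{\operatorname{Im}z\ge\varepsilon}|g(z)|\langle z\rangle^{-3/2}.$$
By (L3), $N<\infty$. Since $G$ is balanced, $|g(i)|\le A$.

*Step 1: a gain near the real axis.* Put $K=A+|\tau|+N$. On $\operatorname{Im}z=1$ we have $v\le CK\langle z\rangle^{3/2}$. Fix $s\in\mathbb R$. For a suitable absolute $C'$, the harmonic function
$$C'K\langle s\rangle^{3/2}\cosh(\operatorname{Re}z-s)\sin(\operatorname{Im}z)$$
majorizes $v$ on both sides of the strip $0\le\operatorname{Im}z\le1$. By the Phragmén–Lindelöf principle it majorizes $v$ inside. Therefore
$$v(s+iy)\le CKy\langle s\rangle^{3/2},\qquad0\le y\le1. \tag{3.3}$$
On $\operatorname{Im}z=\varepsilon$ we have $g=w$ and $|w|\le A+v$. So
$$|g(s+i\varepsilon)|\le D\langle s\rangle^{3/2},\qquad D=C(A+\varepsilon|\tau|+\varepsilon N).$$

*Step 2: return to the half-plane.* With $\zeta=z-i\varepsilon$, let
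$$P(\zeta)=\frac{\operatorname{Im}\zeta}\pi\int_{\mathbb R}\Big(\frac1{|\zeta-s|^2}-\frac1{1+s^2}\Big)g(s+i\varepsilon)\,ds .$$
For $|s|\le2\langle\zeta\rangle$ we estimate the two terms separately. For $|s|>2\langle\zeta\rangle$ their difference is $O(\langle\zeta\rangle|s|^{-3})$. This gives $|P|\le CD\langle\zeta\rangle^{3/2}$.

The harmonic function $g-P$ vanishes on $\operatorname{Im}\zeta=0$ and is $O(\langle\zeta\rangle^{3/2})$. By reflection and Liouville's theorem it equals $a\operatorname{Im}\zeta$. Evaluating at $z=i$ gives $|a|\le C(A+D)$. Hence
$$N\le C(A+\varepsilon|\tau|+\varepsilon N).$$
If $C_0$ is large, the last term is absorbed, and $N\le C(A+\varepsilon|\tau|)$.

Since $\varepsilon|\tau|=4|t|hH$, this proves (3.1). Estimate (3.2) follows from (3.3) when $0\le \operatorname{Im}z\le1$, from $v\le|b|+2A$ and (3.1) when $\operatorname{Im}z\ge1$, and by symmetry in the lower half-plane. ∎

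**Proposition 3.3 (rigidity).** *Let $E$ be a $0$-link from $(\gamma_0,0)$ to $(\gamma_1,0)$ with gain $b$. Then $d=-\lim_{\eta\to\infty}b(i\eta)/\eta$ exists, and*
$$E=\Psi_{\gamma_0}(d,0),\qquad\gamma_1=\gamma_0(\cdot+d).$$

*Proof.* For large $H$, choose $d_H$ so that $E\Psi_{\gamma_0}(0,d_H)$ is balanced at $iH$. By (3.2), its norm tends to $1$ locally uniformly in $\lambda$ as $H\to\infty$. Estimate (2.3) at $\lambda=3ih$ then shows that $d_H$ is bounded.

Let $d$ be a limit point. The entire function $E\Psi_{\gamma_0}(0,d)$ has norm one, so it equals its value $I$ at $0$. Now (W2) gives $b(i\eta)=-\eta d+O(1)$, and (L1) gives $\gamma_1(0)=\gamma_0(d)$.

Apply this conclusion to $\Psi_{\gamma_1}(x,0)E$, whose gain at $i\eta$ is $-\eta(d+x)+O(1)$. We obtain $\gamma_1(x)=\gamma_0(d+x)$. ∎

## 4. A global a priori bound

For a regular solution put
$$U=i\lambda\hat T,\qquad V=i\lambda\hat\chi_t+2i\lambda^2\hat T .$$
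Equation (1.1) gives $[U,V]=2i\lambda^2\hat T_x$. Hence $U_t-V_x+[U,V]=0$ in distributions. It follows that there is a locally Lipschitz matrix $\Psi(P,P';\lambda)$, where $P=(t,x)$, with
$$\Psi_x=U\Psi,\qquad\Psi_t=V\Psi,\qquad\Psi(P',P')=I .$$

To justify this at our regularity, mollify $U$ and $V$. The error in the compatibility condition is $F_\epsilon=[U_\epsilon,V_\epsilon]-[U,V]_\epsilon$. It tends to zero locally uniformly, because $U$ is continuous and $V$ is locally bounded. Solve the mollified equations first in $t$ through $P'$, then in $x$. The defect $D=\partial_t\Psi_\epsilon-V_\epsilon\Psi_\epsilon$ solves $D_x=U_\epsilon D+F_\epsilon\Psi_\epsilon$ with zero data, so it tends to zero. The Arzelà–Ascoli theorem gives $\Psi$.

The matrix $\Psi$ is entire in $\lambda$ and satisfies (L1). The expansion at $0$ is Sym's formula, obtained by differentiating the two equations at $\lambda=0$.

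Next observe that
$$V-4\xi U=i\lambda\hat\chi_t-2i|\lambda|^2\hat T ,$$
whose Hermitian part is $-\eta\hat\chi_t$. Integrate along almost every line of velocity $-4\xi$, and use continuity. This gives
$$\log\big\|\Psi\big((t,x),(0,x+4\xi t);\lambda\big)\big\|\le|\eta|\,\Big|\int_0^t\|T_x(s)\|_\infty\,ds\Big|. \tag{4.1}$$

**Proposition 4.1.** *Let $\chi$ be a regular solution with $\chi(0)\in\mathcal X(h,A)$. Then, with an absolute constant $C$,*
$$\chi(t)\in\mathcal X(h,\,2A+Ch^2|t|).$$
*Moreover, $\Psi((t,x),(0,y))$ is a $t$-link of level $h$ from $(\chi(0),y)$ to $(\chi(t),x)$.*

*Proof.* Transport a Weyl pair of $\chi(0)$ by $\Psi$, and call the result $\psi_\pm(t,x,\lambda)$. Fix $t$.

*Qualitative bounds.* By (4.1), $\psi_\pm(t,\cdot)$ decays at $\pm\infty$ when $\eta>2h$. The curve $\chi(t)$ has bounded curvature, so it lies in some $\mathcal X(h',A')$ with $h'\ge h$. For $\eta>2h'$ the transported solutions are therefore multiples of its Weyl solutions, and they satisfy (W1) and (W2) with constants $h',A'$. For $h<\eta\le2h'$, their product is bounded by (4.1). Thus
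$$B:=\max\Big(A,\ \sup_{x\in\mathbb R,\ \lambda\in\Pi_h}\log\big(|\psi_+(t,x)||\psi_-(t,x)|\big)\Big)<\infty .$$

For $x\le y$, consider the subharmonic function
$$F(\lambda)=\log\big(|\psi_+(t,y)||\psi_-(t,x)|\big)+\eta(y-x).$$
By (2.2), $F\le B+2\eta(y-x)$. Also $F$ is bounded above for $\eta>2h'$. The maximum principle for functions bounded above gives $F\le B+2h(y-x)$ on $\Pi_h$. Since
$$0\le\log\frac{|\psi_+(t,y)|}{|\psi_+(t,x)|}+\eta(y-x)\le F,$$
the transported pair is a Weyl pair, and $\chi(t)\in\mathcal X(h,B)$.

For fixed $x,y$, estimate (4.1) and (W2) at time $0$ give
$$\log\frac{|\psi_+(t,x)|}{|\psi_+(0,y)|}=-\eta(x+4\xi t-y)+O(\langle\lambda\rangle)=-2t\operatorname{Im}(\lambda^2)+O(\langle\lambda\rangle).$$
So $\Psi((t,x),(0,y))$ is a $t$-link.

*The bound for $B$.* Let $H=C_1h$ with $C_1\geq C_0$. Given $x$ and $\xi_0$, choose $y$ so that this link is balanced at $\xi_0+iH$. For $\lambda=\xi_0+i\eta$ with $h<\eta\le2h$, estimate (3.2) gives
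$$\log\big(|\psi_+(t,x)||\psi_-(t,x)|\big)\le A+2\log\|\Psi((t,x),(0,y))\|\le A+C\frac hH(B+|t|H^2).$$
The last expression does not depend on $x$ or $\xi_0$. By the maximum principle it bounds the left side on all of $\Pi_h$, and so it bounds $B$. Choosing $C_1\ge 2C$ gives $B\le2A+2CC_1h^2|t|$. ∎

## 5. Proof of Theorem B

**Definition 5.1.** A continuous family of curves on a compact interval $J\ni0$ is **canonical** if it stays in some $\mathcal X(h,A)$ and there are $t$-links $G(t)$ of level $h$ from $(\chi(0),0)$ to $(\chi(t),0)$, continuous in $(t,\lambda)$, with $G(0)=I$.

Shifts of canonical families are canonical.

**Lemma 5.2.** *Two canonical families with the same initial curve differ by a shift $c$. Their links satisfy $\tilde G(t)=\Psi_{\chi(t)}(c(t),0)G(t)$.*

*Proof.* Apply Proposition 3.3 to $\tilde G(t)G(t)^{-1}$. This gives $c(t)$, with $c(0)=0$. By (2.3), $c$ is bounded. If $t_n\to t$ and $c(t_n)\to c'$, then $\Psi_{\chi(t)}(c',0)=\Psi_{\chi(t)}(c(t),0)$ for all $\lambda$. So $c'=c(t)$ by (2.3), and $c$ is continuous. ∎

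**Proposition 5.3.** *Let $\chi_n$ be regular solutions on a compact interval $J\ni0$, with $\chi_n(0)\in\mathcal X(h,A)$ converging to $\chi_0$. Then suitable shifts of $\chi_n$ converge locally uniformly to a canonical family. The limit satisfies the Hausdorff estimate of Theorem B, with $C=C(h,A,J)$.*

*Proof.* We first estimate one solution and omit the index $n$. Constants depend only on $h,A,J$. By Proposition 4.1, all the curves $\chi(t)$ lie in a fixed $\mathcal X(h,A_*)$, and $\Psi((t,y),(s,x))$ is a $(t-s)$-link of level $h$.

*Choice of the shift.* Using the transported Weyl pair, put
$$\beta(t,x)=\log|\psi_+(t,x,3ih)|,\qquad F(t,c)=\int_0^{L_0}\beta(t,c+x)\,dx,\qquad L_0=\frac{A_*+1}h .$$
The function $\beta$ is $3h$-Lipschitz in $x$, and (W2) gives $\partial_cF\le-1$. So the equation $F(t,c(t))=F(0,0)$ defines a continuous function $c$ with $c(0)=0$.

*Equicontinuity.* For $s\ne t$, let $r=|t-s|^{1/2}$ and $H=\Lambda/r$. Here $\Lambda$ is fixed so that $H\ge C_0h$ for all $s,t\in J$. For each $x$, choose $y(x)$ so that $G_x=\Psi((t,y(x)),(s,x))$ is balanced at $iH$. By (3.2), $\|G_x\|\le C$ on $|\lambda|\le H$. The Schwarz lemma gives
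$$\|G_x(\lambda)-I\|\le Cr|\lambda|\qquad(|\lambda|\le H). \tag{5.1}$$
Taking the derivative at $0$, and the value at $3ih$, we obtain
$$|\chi(t,y(x))-\chi(s,x)|+|\beta(t,y(x))-\beta(s,x)|\le Cr. \tag{5.2}$$

Write $\Delta x=x-x'$ and $\Delta y=y(x)-y(x')$. Balancing and (W2) at $iH$ give
$$H|\Delta y-\Delta x|\le2A_*+2h|\Delta x|+2h|\Delta y|.$$
Put $d=y(c(s))$. Since $H\ge4h$, it follows that
$$|y(c(s)+x)-d-x|\le Cr\langle x\rangle. \tag{5.3}$$
By (5.2) and (5.3), $|F(t,d)-F(s,c(s))|\le Cr$. Hence $|d-c(t)|\le Cr$, and
$$|\chi(t,c(t)+x)-\chi(s,c(s)+x)|\le C\langle x\rangle|t-s|^{1/2}.$$

Let $G(t)=\Psi((t,c(t)),(0,0))$. Then
$$G(t)G(s)^{-1}=\Psi_{\chi(t)}(c(t),d)\,G_{c(s)} .$$
Taking $s=0$ and using (3.1) and (3.2), we see that $G(t)$ satisfies (L1) and (L3) with uniform constants. In the strip $h<\eta<2h$ we use here that $|b|\le\log\|G\|$. By (5.1), $G(t)$ is also equicontinuous in $t$, locally uniformly in $\lambda$.

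*The limit.* Along a subsequence, the shifted solutions, the links $G_n(t)$ and the initial Weyl pairs all converge. By Lemma 2.3 and the uniform bounds, the limit family is canonical. Its function $F$, defined by transporting the initial Weyl pair with $G(t)$, satisfies $F(t,0)=F(0,0)$. By Lemma 5.2 and the strict monotonicity of $F$, any two subsequential limits coincide. So the whole sequence converges.

The Hausdorff estimate follows from (5.2). For fixed $x$, the points $y(c(s)+x)-c(t)$ stay bounded by (5.3), so the estimate passes to the limit. ∎

**Proposition 5.4.** *A continuous family of curves on $[0,t_1)$ that is a regular solution on $(0,t_1)$ is canonical on every $[0,t_2]$ with $t_2<t_1$. Two such families with the same initial curve are equal.*

*Proof.* The curve $\chi(t_1/2)$ has bounded curvature. Applying Proposition 4.1 from that time shows that all $\chi(t)$, $0<t<t_1$, lie in one class $\mathcal X(h,A)$. Proposition 5.3 therefore applies to $\chi_n(t)=\chi(t+1/n)$ on $[0,t_2]$. With the shifts constructed there, $\chi(t+1/n,x+c_n(t))$ converges to a canonical family $\bar\chi$.

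We show that the $c_n$ are equicontinuous. If this fails at $0$, then along a subsequence there are $t_n\to0$ with, say, $c_n(t_n)\ge\epsilon>0$. For each $a\in[0,\epsilon]$, choose $s_n\le t_n$ with $c_n(s_n)=a$. In the limit, $\chi(0,a)=\bar\chi(0,0)$ for all these $a$. This contradicts $|T|=1$.

On $[t_0,t_2]$ with $t_0>0$, the quantity $|\partial_t\beta_n|\le3h\|\partial_xT_n\|_\infty$ is uniformly bounded. So the $c_n$ are uniformly Lipschitz there. A subsequence of $c_n$ thus converges uniformly. Hence $\bar\chi$ is a shift of $\chi$, and $\chi$ is canonical.

If $\tilde\chi$ is a second such family, Lemma 5.2 gives $\tilde\chi(t,x)=\chi(t,x+c(t))$. For $t>0$ both families are locally Lipschitz, and $\chi(t,\cdot)$ is locally bi-Lipschitz, locally uniformly in $t$. So $c$ is locally Lipschitz for $t>0$, and $\tilde\chi_t=\chi_t+c'T$ a.e. Both velocities are orthogonal to $T$. Therefore $c'=0$, and $c=0$. ∎

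**Lemma 5.5.** *Let $\chi$ be canonical, and suppose $\chi_0(\cdot+L)=\mathcal R\chi_0$ for an orientation-preserving rigid motion $\mathcal R$. Let $\varrho\in SU(2)$ represent its rotation part by conjugation. Then $\chi(t,\cdot+L)=\mathcal R\chi(t)$, and $\operatorname{tr}\big(\varrho^{-1}\Psi_{\chi(t)}(a+L,a;\lambda)\big)$ is independent of $t$ and $a$.*

*Proof.* Let $G=G(t)$. Then $\varrho G\varrho^{-1}$ is a $t$-link from $(\chi_0,L)$ to $(\mathcal R\chi(t),0)$ with the same gain as $G$. So
$$E=\varrho G\varrho^{-1}\Psi_{\chi_0}(L,0)G^{-1}$$
is a $0$-link from $(\chi(t),0)$ to $(\mathcal R\chi(t),0)$, with gain $-\eta L+O(1)$. Proposition 3.3 gives the symmetry and $E=\Psi_{\chi(t)}(L,0)$. This proves the trace identity for $a=0$. By the symmetry, changing $a$ conjugates the matrix by $\Psi_{\chi(t)}(a,0)$. ∎

*Proof of Theorem B.* A curve with $T'\in C_c^\infty$ generates a global smooth regular solution. This is classical: its filament function lies in $C_c^\infty$, the cubic Schrödinger equation is globally well posed in $H^k(\mathbb R)$ for every integer $k\geq1$, and Hasimoto's construction applies (see [H] and [BV2, §4.3]).

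Apply Lemma 2.4 and Proposition 5.3 to the solutions starting from the standard approximations of $\chi_0$. This gives a canonical family on each $[-N,N]$. By Lemma 5.2 we can shift these families successively so that they extend one another. This defines $\chi$.

Part 1 follows from Lemmas 2.3, 2.4 and 5.2 and Proposition 5.3. Part 3 is contained in Proposition 5.3. Part 4 follows from Proposition 5.4 and Lemma 5.2.

For part 2, take a smooth solution, with $X(\chi)$ vanishing near the endpoints of integration. Since $\chi_t\wedge T=T_x$, two integrations by parts give
$$\frac d{dt}\int X(\chi)\cdot T=\int\operatorname{curl}X(\chi)\cdot T_x=-\int\big(D(\operatorname{curl}X)(\chi)T\big)\cdot T .$$
For large $n$ this applies to the smooth approximants on $[x_1+c_n(t),x_2+c_n(t)]$, because $X(\chi_n)$ vanishes near the moving endpoints. The strong convergence in part 1 gives (1.4).

Periodicity is preserved by Lemma 5.5. For a closed curve and a given time, split $X$ into finitely many fields, each of whose supports misses some point of the curve. For each piece, (1.4) holds at nearby times on a period starting at that point. Summing proves (1.4) over a period, locally in time and hence globally. ∎

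## 6. Proof of Theorem A

**Proposition 6.1.** *Let $\chi$ be the smooth solution with $(\ell,\delta)$-tame datum satisfying $T_0'\in C_c^\infty$. For $0<t\le t_*$,*
$$\|T_x(t)\|_\infty\le C(\ell,\delta,t_*)\,\kappa(\mathbb R)\,t^{-1/2}.$$
*On a compact subset of $\{t>0\}$, the derivative $\partial_x^{m+1}T$ is bounded in terms of that set, $m,\ell,\delta$ and $\int\langle y\rangle^md\kappa$.*

*Proof.* By Lemma 2.4 and Proposition 4.1, the solution stays in a fixed $\mathcal X(h,A_*)$ up to time $t_*$. Fix $P=(t,x)$. Put $H=\Lambda t^{-1/2}$, where $\Lambda=\Lambda(\ell,\delta,t_*)$ is large, and in particular $H\geq C_0h$. For $j\in\mathbb Z$, choose $y_j$ so that
$$G_j=\Psi(P,(0,y_j))$$
is balanced at $\lambda_j=jH+iH$. Let $b_j$ be its gain.

*Step 1: spacing of the $y_j$.* Estimate (3.1) at $z=1+i$ gives
$$b_j(\lambda_{j+1})=-4\Lambda^2+O(A_*+h\Lambda\sqrt{t_*}).$$
Since $G_{j+1}$ is balanced at $\lambda_{j+1}$, we also have
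$$b_j(\lambda_{j+1})=\log\frac{|\psi_+(0,y_{j+1},\lambda_{j+1})|}{|\psi_+(0,y_j,\lambda_{j+1})|}.$$
Now use (W2) and $H\ge4h$. For $\Lambda$ large enough,
$$2\Lambda\sqrt t\le y_{j+1}-y_j\le10\Lambda\sqrt t. \tag{6.1}$$
Also, (4.1) at $\lambda=iH$ and (W2) give
$$|y_0-x|\le\frac{2A_*}H+2\int_0^t\|T_x(s)\|_\infty\,ds. \tag{6.2}$$
Set $\omega_j=\int e^{-cH|y-y_j|}d\kappa(y)$, with $c$ as in (2.5). By (6.1), $\omega_{j\pm1}\le C\omega_j$ and $\kappa([y_{j-1},y_j])\le C\omega_j$. Moreover, for $k\ge0$,
$$\sum_j\langle j\rangle^k\omega_j\le C_k\int\Big\langle\frac{y-y_0}{\sqrt t}\Big\rangle^kd\kappa(y). \tag{6.3}$$

*Step 2: extension of $Q$ across the real axis.* Let $R_j=\{jH\le\xi\le(j+1)H,\ |\eta|\le H\}$ and $Z_j=G_j\hat T_0(y_j)G_j^{-1}$. Define
$$\mathcal Q(\lambda)=\begin{cases}Q(P,\lambda),&\eta>H,\\ Z_j(\lambda),&\lambda\in\operatorname{int}R_j,\\ Q(P,\bar\lambda)^*,&\eta<-H.\end{cases}$$
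By (3.2), (2.2) and (6.1), $\|\Psi(P,(0,y);\lambda)\|\le C$ for $\lambda\in R_j$ and $y\in[y_{j-1},y_j]$. So $\mathcal Q$ is bounded and piecewise holomorphic. We estimate its jumps.

On the top side of $R_j$, the jump is
$$G_j\big(Q((0,y_j),\lambda)-\hat T_0(y_j)\big)G_j^{-1},$$
which is $O(\omega_j)$ by (2.5). The same bound holds on the bottom side, because $Z_j(\bar\lambda)^*=Z_j(\lambda)$.

On the left side, since $\hat T_0$ commutes with the coefficient in (2.1),
$$Z_j-Z_{j-1}=\int_{y_{j-1}}^{y_j}\Psi(P,(0,y))\,\hat T_0'(y)\,\Psi(P,(0,y))^{-1}dy=O(\omega_j).$$
Thus $\mu=\bar\partial\mathcal Q$ is a finite matrix-valued measure, supported on the sides of the rectangles, with $|\mu|(R_j)\le CH\omega_j$.

*Step 3: expansion at infinity.* The difference between $\mathcal Q$ and the Cauchy transform of $\mu$ is entire and has bounded means on unit discs. It is therefore constant. Letting $\lambda=i\eta\to\infty$ and using Lemma 2.4 identifies the constant:
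$$\mathcal Q(\lambda)=\hat T(P)+\frac1\pi\int\frac{d\mu(\zeta)}{\lambda-\zeta}.$$
By (6.2) and (6.3), all moments of $|\mu|$ are finite, locally uniformly in $x$. So, along $\lambda=i\eta\to\infty$, there is an asymptotic expansion $Q\sim\sum_{k\ge0}Q_k\lambda^{-k}$, locally uniform in $x$. Here $Q_0=\hat T$ and
$$\|Q_{k+1}\|=\Big\|\frac1\pi\int\zeta^kd\mu\Big\|\le C_k\,t^{-\frac{k+1}2}\int\Big\langle\frac{y-y_0}{\sqrt t}\Big\rangle^kd\kappa(y). \tag{6.4}$$
Inserting the expansion in the integrated form of $Q_x=i\lambda[\hat T,Q]$ gives
$$\partial_xQ_k=i[Q_0,Q_{k+1}].$$
For $k=0$ we obtain $|T_x|\le2\|Q_1\|\le C\kappa(\mathbb R)t^{-1/2}$.

Then (6.2) gives $|y_0-x|\le C(1+\kappa(\mathbb R))\sqrt t$. By the recursion, $\partial_x^{m+1}\hat T$ is a universal polynomial in $Q_0,\dots,Q_{m+1}$. So (6.4) proves the last assertion. ∎

*Proof of Theorem A.* Negative times are handled by the symmetry $\chi(t,x)\mapsto\chi(-t,-x)$. Let $\chi_n$ start from the standard approximations of $\chi_0$. By Proposition 6.1,
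$$|\partial_t\chi_n|=|\partial_xT_n|\le C\kappa(\mathbb R)|t|^{-1/2}\qquad(0<|t|\le t_*).$$
A subsequence therefore converges locally uniformly on $\mathbb R^2$. On compact subsets of $\{t\ne0\}$, the tangents converge uniformly and their $x$-derivatives converge weak-$*$. The limit is thus a regular solution for $t\ne0$ and satisfies (1.3). It is continuous and $|t|^{-1/2}$ is locally integrable, so (1.1) holds in distributions across $t=0$.

The higher derivative bounds pass to the limit. When all moments of $\kappa$ are finite, the equation gives smoothness in $t$ as well. Uniqueness is Proposition 5.4. ∎

*Remark.* If $\kappa(\mathbb R)\le\pi-\delta$, every dilate of $\chi_0$ is $(1,\delta)$-tame. By scaling, (1.3) then holds for all $t\ne0$, with $C=C(\delta)$.

## 7. Proof of Theorem C

Place a vertex of $\chi_0$ at $x=0$, and write $\gamma=\chi(t)$ and $G=G(t)$. The symbol $\cong$ means equality of parametrized curves up to an orientation-preserving rigid motion. By Lemma 5.5, $\gamma$ has period $M\ell$ and $\gamma(\cdot+\ell)\cong\gamma$.

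**Step 1: Galilean symmetry.** For real $\nu$, let $\gamma^\nu$ be a curve with tangent
$$\hat T^\nu(x)=\Psi_\gamma(x,0;\nu)^{-1}\hat T(x)\Psi_\gamma(x,0;\nu).$$
It has the Weyl pair $\Psi_\gamma(x,0;\nu)^{-1}\psi_\pm(x,\lambda+\nu)$.

Let $\nu\in\frac\pi\ell\mathbb Z$. The transfer matrix of $\chi_0$ across each side equals $\pm I$ at $\lambda=\nu$, so $T_0^\nu=T_0$. Hence
$$\tilde G(\lambda)=G(\nu)^{-1}G(\lambda+\nu)$$
is a $t$-link from $(\chi_0,0)$ to a rotated copy of $(\gamma^\nu,0)$, translated so that (L1) holds. Its gain is $b(\lambda+\nu)$, where $b$ is the gain of $G$.

By Lemma 2.2 and (L3), $b=-2t\operatorname{Im}(\lambda^2)+g+O(1)$, with $g$ harmonic and $g=O(\langle\lambda\rangle^{3/2})$. The interior gradient estimate gives
$$b(i\eta+\nu)-b(i\eta)=-4t\nu\eta+O(\eta^{1/2}).$$
Proposition 3.3, applied to $\tilde GG^{-1}$, yields $\gamma^\nu\cong\gamma(\cdot+4t\nu)$. In particular,
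$$\gamma^{\pi/\ell}\cong\gamma(\cdot+p\ell/q),\qquad\gamma^{q\pi/\ell}\cong\gamma(\cdot+p\ell)\cong\gamma. \tag{7.1}$$

**Step 2: the curve is a polygon.** Let $\nu=q\pi/\ell$. By (7.1), there is a constant $W_0\in SU(2)$ such that $W(x)=\Psi_\gamma(x,0;\nu)W_0$ commutes with $\hat T(x)$ a.e. Write $W=\alpha I+i\hat{\mathbf w}$, where $\alpha^2+|\mathbf w|^2=1$. Commutation and $W'=i\nu\hat TW$ give
$$T\wedge\mathbf w=0,\qquad\mathbf w'=\nu\alpha T,\qquad\alpha'=-\nu\,T\cdot\mathbf w .$$
On a component of $\{\mathbf w\ne0\}$, the direction $e=\mathbf w/|\mathbf w|$ is therefore constant, and $T=\pm e$.

If $T=\pm e$ on an interval $[x,y]$, then $\log\|\Psi_\gamma(y,x;i\eta)\|=\eta\,|\int_x^yT\cdot e|$. By (2.3), the sign must be constant. So $T$ is constant on each component. There $|\mathbf w|=|\sin(\nu x+\mathrm{const})|$, and the component has length exactly $\pi/\nu=\ell/q$.

The set $\{\mathbf w=0\}$ is null, since a.e. on it we have both $\mathbf w'=0$ and $|\mathbf w'|=\nu$. Hence this set equals $a+(\ell/q)\mathbb Z$ for some $a$. So $\gamma$ is a polygon with these vertices. The sign argument above also excludes cusps.

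**Step 3: the angles.** Let $s=\ell/q$, and let $T_j$ be the tangent on $(a+js,a+(j+1)s)$. Let $\rho_j$ be the angle between $T_{j-1}$ and $T_j$. The transformation $\gamma\mapsto\gamma^\nu$ preserves each $\rho_j$. So (7.1) and the symmetry give $\rho_{j+p}=\rho_j=\rho_{j+q}$, and all the angles have one value $\rho$. Since $\gamma$ is closed and has no cusps, $0<\rho<\pi$.

The transfer matrix across side $j$ is $e^{i\lambda s\hat T_j}$. Conjugation by $e^{-i\nu s\hat T_j}$ is the rotation by $2\nu s$ about $T_j$. So the transformation adds $2\nu s$ to each torsion angle. By (7.1), $\tau_{j+p}=\tau_j+2\pi/q$. By the symmetry, $\tau_{j+q}=\tau_j$.

Choose $F_j\in SU(2)$ conjugating $\sigma_3$ to $\hat T_j$ and $\sigma_2$ to $\hat B_j$. Then
$$F_{j+1}=\pm F_je^{-i\tau_j\sigma_3/2}e^{-i\rho\sigma_2/2},\qquad F_q=\pm\varrho F_0,$$
with $\varrho$ as in Lemma 5.5 for $L=\ell$. Thus $\varrho^{-1}\Psi_\gamma(a+\ell,a;\lambda)$ is conjugate to
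$$\pm\prod_{j=q-1}^{0}e^{i\rho\sigma_2/2}\,e^{i(\lambda s+\tau_j/2)\sigma_3}.$$
The coefficient of $e^{i\lambda\ell}$ in its trace is $\pm\cos^q(\rho/2)\,e^{\frac i2\sum\tau_j}$. For $\chi_0$, the same calculation gives $\pm\cos(\pi/M)$. By Lemma 5.5 the two coefficients agree. This proves $\cos^q(\rho/2)=\cos(\pi/M)$ and $\sum\tau_j=0$ modulo $2\pi$.

Finally, let $\bar p$ be an inverse of $p$ modulo $q$. Then $\tau_j=\tau_0+2\pi\bar pj/q$. The condition on the sum fixes $\tau_0$ modulo $2\pi/q$, and the remaining choices only relabel the sides. Side lengths, exterior angles and torsion angles determine a polygon up to a rigid motion. ∎
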